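\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\title{Worst-Case to Average-Case Reductions for Counting Cliques\\ at the Optimal Success Thresholds}
\author{Claude}
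\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Counting $k$-cliques in an Erd\H{o}s--R\'enyi graph is known to be as hard as counting them in an arbitrary graph, provided that the average-case algorithm rarely errs. For $k\ge4$, known reductions tolerate only an error rate exponentially small in $k^2$. Boix-Adser\`a, Brennan, and Bresler asked whether high error rates can be tolerated. Goldreich asked whether, for the parity of the count, every success probability above one half suffices.

We answer both questions affirmatively for every fixed $k$. If an algorithm predicts the parity of the number of $k$-cliques on a $1/2+\eps$ fraction of all $n$-vertex graphs, then $\eps^{-O(1)}$ non-adaptive calls to it and $\eps^{-O(1)}n^2$ additional time determine the parity on \emph{every} $n$-vertex graph. The analogous statement holds modulo any fixed prime $q$ at success $1/q+\eps$, for every constant edge density, and for hypergraphs. The proof adapts the rank-one perturbations recently used by Zamir to amplify algorithms for matrix inversion. For the exact count, we give a near-linear-time reduction that needs success probability only $1/\polylog n$.
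\end{abstract}

\section{Introduction}\label{sec:intro}

Counting the $k$-cliques of a graph is a basic problem of parameterized and fine-grained complexity. Matrix multiplication speeds up exhaustive search~\cite{NP85}, but under the Exponential Time Hypothesis the running-time exponent must still grow linearly with $k$~\cite{CHKX06}. A worst-case to average-case reduction transfers this hardness to random graphs. Its strength is measured by how little it demands of the average-case algorithm. A reduction that needs success $99.9\%$ shows that a few graphs are hard. A reduction that needs only an advantage over guessing shows that the answer is unpredictable.

Goldreich and Rothblum~\cite{GR18} gave a reduction that needs success only $1/\polylog n$, on a distribution of graphs designed for the purpose. Boix-Adser\`a, Brennan, and Bresler~\cite{BBB19} reached the Erd\H{o}s--R\'enyi distribution $G(n,p)$, at the price of requiring success $1-1/\polylog n$. They posed the problem of tolerating high error on that distribution. For the parity of the count on $G(n,1/2)$ they tolerated a small constant error, which Goldreich~\cite{Gol20} improved to $\exp(-O(k^2))$. Goldreich then asked whether, for every $k\ge3$ and every constant success probability above $1/2$, there is a reduction for parity running in time $\widetilde O(n^2)$.

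The number of $k$-cliques is a polynomial of degree $d=\binom k2$ in the edge variables, and two such polynomials can differ on only a $2^{-d}$ fraction of the Boolean cube. This limits arguments that use only the degree. Amireddy, Behera, Paraashar, Srinivasan, and Sudan~\cite{ABP25} reached the limit, with local correction up to error $2^{-d-1}$ and local list correction up to error $2^{-d}$. Nareddy and Mishra~\cite{NM24} handled success $1/2+\eps$ when the set of correctly answered graphs is itself chosen at random. To our knowledge, large adversarial error rates have been handled only for triangles. Hirahara and Shimizu~\cite{HS22,HS23} treated their parity, and Shimizu and Yasunaga~\cite{SY26} gave a nonuniform reduction for their exact number.

Zamir~\cite{Zam26} recently showed how to amplify any positive success probability for matrix inversion. His reduction adds a few random rank-one matrices to the input. The spectral gap of this walk spreads the algorithm's success over almost all inputs, and the Woodbury identity undoes the perturbation. Couteau, Melissaris, and Sajith~\cite{CMS26} developed the same walk for several other problems, among them the parity of triangles. In these applications the effect of a rank-one update can be computed in quadratic time. For $k$-cliques, computing it means counting weighted copies of $K_k$ with one edge removed, and for large $k$ no such algorithm is expected to exist.

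We show that the average-case algorithm can itself be made to compute these updates. This answers Goldreich's question, and the tools developed along the way also answer the question of~\cite{BBB19}.

\subsection{Counting modulo a prime at the optimal threshold}

Write $\cl(G)$ for the number of $k$-cliques in $G$. Success probabilities are over both the input and the coins of the average-case algorithm $\cA$. All our reductions are uniform and use $\cA$ as a black box, on inputs with exactly $n$ vertices. Their running times exclude the time spent inside $\cA$.

\begin{theorem}[Parity of cliques]\label{thm:parity}
For every $k\ge3$ there is a constant $C$ with the following property. Let $0<\eps\le1/2$, and suppose that
\[
\Pr_{G\sim G(n,1/2)}\bigl[\cA(G)\equiv\cl(G)\pmod 2\bigr]\ge\frac12+\eps .
\]
Then $\cl(G)\bmod2$ can be computed on every $n$-vertex graph, with probability at least $2/3$, using $O(\eps^{-C})$ non-adaptive calls to $\cA$ and $O(\eps^{-C}n^2)$ time.
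\end{theorem}

For constant $\eps$ the reduction makes a constant number of calls and runs in linear time, which is more than Goldreich asked for. It preserves the running-time exponent whenever $\eps=n^{-o(1)}$. Detecting a $k$-clique reduces to computing the parity~\cite{BBB19,Gol20}. Hence, under the randomized Exponential Time Hypothesis, predicting the parity on a uniform graph with any constant advantage takes time $n^{\Omega(k)}$.

The result extends to other moduli, other densities, and hypergraphs. Let $G^{(s)}(n,p)$ be the random $s$-uniform hypergraph that contains each $s$-set independently with probability $p$. A $k$-clique is a $k$-set all of whose $s$-subsets are edges.

\begin{theorem}[Every prime and every density]\label{thm:modular}
Fix $k>s\ge2$, a prime $q$, and $p\in(0,1)$. There is a constant $C$ with the following property. Let $0<\eps\le1/2$, and suppose that
\begin{equation}\label{eq:hypothesis}
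\Pr_{G\sim G^{(s)}(n,p)}\bigl[\cA(G)\equiv\cl(G)\pmod q\bigr]\ge\frac1q+\eps .
\end{equation}
Then $\cl(G)\bmod q$ can be computed on every $n$-vertex $s$-uniform hypergraph, with probability at least $2/3$, using $O(\eps^{-C})$ non-adaptive calls to $\cA$ and $O(\eps^{-C}n^s)$ time.
\end{theorem}

The threshold $1/q$ is optimal, since a random guess attains it.

\subsection{Exact counting from any positive success probability}

For the exact count, it is enough that $\cA$ be correct occasionally. Put $\bar p=\min\{p,1-p\}$.

\begin{theorem}[Exact counting]\label{thm:exact}
For all $k>s\ge2$ there is a constant $C$ with the following property. Let $p,\eps\in(0,1)$, possibly depending on $n$, and suppose that
\[
\Pr_{G\sim G^{(s)}(n,p)}\bigl[\cA(G)=\cl(G)\bigr]\ge\eps .
\]
Then $\cl(G)$ can be computed on every $n$-vertex $s$-uniform hypergraph, with probability at least $2/3$, using $O(Q)$ calls to $\cA$ and $O(Qn^s)$ time, where
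\[
Q=\Bigl(\frac{\log n}{\eps\,\bar p}\Bigr)^{C}.
\]
\end{theorem}

Thus the error tolerance that Goldreich and Rothblum obtained for their distribution holds for Erd\H{o}s--R\'enyi graphs of any constant density. For $k=3$, the theorem removes the nonuniformity from~\cite{SY26}. Our results also extend to induced copies of any fixed hypergraph (Corollary~\ref{cor:induced}). Table~\ref{tab:results} compares the thresholds.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Average-case problem & Previous success requirement & New requirement\\
\midrule
Parity, $p=1/2$ & $1-2^{-d-1}+\eps$ \ \cite{ABP25} & $1/2+\eps$\\
Count modulo a fixed prime $q$, $p=1/2$ & $1-2^{-d-1}+\eps$ \ \cite{ABP25} & $1/q+\eps$\\
Exact count, $p=1/2$ & $1-2^{-d-1}+\eps$ \ \cite{ABP25} & $1/\polylog n$\\
Exact count, any constant $p$ & $1-1/\polylog n$ \ \cite{BBB19} & $1/\polylog n$\\
\bottomrule
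\end{tabular}
\caption{Success probabilities on $G(n,p)$ that suffice for an $\widetilde O(n^2)$-time reduction from the worst case. Here $k\ge4$, $d=\binom k2$, and $\eps>0$ is an arbitrarily small constant.}\label{tab:results}
\end{table}

\subsection{Organization}
In Section~\ref{sec:amplification} we prove an amplification theorem for weighted pattern counts over $\F_q$. In Section~\ref{sec:modular} we connect it to random hypergraphs and deduce Theorems~\ref{thm:parity} and~\ref{thm:modular}. Exact counting is treated in Section~\ref{sec:exact}, and Section~\ref{sec:discussion} lists the questions that remain.

\paragraph{Conventions.}
The integers $k>s\ge2$ are fixed, and $q$ is always prime. The reductions know $p$, $q$, and $\eps$. As in~\cite{BBB19}, a biased coin costs unit time; so do arithmetic and uniform sampling on machine words. A \emph{character} is an additive character of $\F_q$. We use without comment that a procedure correct with probability $2/3$ on every input can be given error $\zeta$ by $O(\log(1/\zeta))$ repetitions and a majority vote.

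\section{Amplification by rank-one perturbations}\label{sec:amplification}

We work here with a multilinear version of clique counting, in which each edge of a fixed pattern $H$ carries its own array of uniformly random weights. Following~\cite{Zam26}, we first use rank-one perturbations to turn a weak algorithm into one that is correct on almost all inputs. We then reach all inputs by the self-correction of Blum, Luby, and Rubinfeld~\cite{BLR93}.

The new ingredient is the replacement for the Woodbury identity. A rank-one array on an edge $e$ only places weights on the vertices of $e$, so the effect of a rank-one update is a count for the smaller pattern $H-e$. In Section~\ref{subsec:deletion} we show that a weak algorithm for $H$ gives a weak algorithm for $H-e$. By induction on the number of edges, the latter becomes a worst-case algorithm. In Section~\ref{subsec:walk} we use it to undo the perturbations.

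\subsection{Patterns and predictors}

A \emph{pattern} $H$ is a nonempty set of $s$-subsets of $[k]$, called edges, and $V(H)$ is their union. Two edges are adjacent if they intersect; connectivity and components refer to this adjacency. We write $K$ for the pattern of all $s$-subsets of $[k]$, and $d=|K|=\binom ks$.

Given dimensions $(m_v)_{v\in V(H)}$, an input is a tuple $x=(x_e)_{e\in H}$, where $x_e$ is an array indexed by $\prod_{v\in e}[m_v]$. Define
\[
T_H(x)=\sum_{i\in\prod_{v\in V(H)}[m_v]}\ \prod_{e\in H}x_e(i_e),
\qquad\text{where } i_e=(i_v)_{v\in e}.
\]
This is linear in each $x_e$. We say \emph{dimension $n$} when every $m_v$ equals $n$. Padding the arrays with zeros does not change $T_H$, because every vertex of $V(H)$ lies in an edge.

\begin{lemma}[Worst-case reductions]\label{lem:elementary}
The following hold over $\mathbb Z$ and over $\F_q$.
\begin{enumerate}[label=(\roman*),topsep=3pt,itemsep=2pt]
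\item If $R$ is an integer and $m_v\ge n/R$ for all $v$, then an evaluation of $T_H$ in dimension $n$ is a sum of at most $R^k$ evaluations in dimensions $(m_v)$.
\item For a pattern $F\subseteq H$ and vectors $w_v$, the vertex-weighted sum
$\sum_i\prod_{v\in V(F)}w_v(i_v)\prod_{e\in F}x_e(i_e)$,
in dimensions at most $n$, is one evaluation of $T_H$ in dimension $n$.
\item For an $n$-vertex hypergraph $G$, the number $\cl(G)$ is one evaluation of $T_K$ in dimension $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), split the range of each $i_v$ into at most $R$ intervals of length at most $m_v$, and pad with zeros.

For (ii), pad to dimension $n$ and put all-ones arrays on the edges of $H\setminus F$. For $v\in V(H)\setminus V(F)$, let $w_v$ be the first unit vector. Then multiply each $w_v$ into the array of one edge containing $v$.

For (iii), let $x_e(i_e)=1$ if the indices $i_v$, $v\in e$, increase strictly with $v$ and form an edge of $G$, and let $x_e(i_e)=0$ otherwise. The nonzero terms of $T_K(x)$ are the cliques $i_1<\dots<i_k$.
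\end{proof}

A \emph{predictor} for $T_H$ over $\F_q$ is a randomized procedure $\cP(x;\rho)$ with values in $\F_q$. The \emph{seed} $\rho$ is sampled independently of $x$ and may be reused between calls. All other coins are fresh in each call. For a character $\chi$, put
\[
N^\chi_\rho(x)=\E\,\chi\bigl(\cP(x;\rho)-T_H(x)\bigr),
\]
where the expectation is over the fresh coins. The \emph{bias} of $\cP$ is
\[
\max_{\chi\ne1}\ \E_\rho\bigl|\E_x N^\chi_\rho(x)\bigr|,\qquad x\text{ uniform}.
\]
Adding an unknown function of the seed to the output does not change the bias. We will need this freedom in Section~\ref{subsec:densities}.

\begin{theorem}[Amplification for connected patterns]\label{thm:patterns}
Fix a connected pattern $H$ and a prime $q$. Let $R\ge2$ be an integer. Suppose that $\cP$ is a predictor for $T_H$ with bias at least $1/R$, in dimensions satisfying $n/R\le m_v\le n$. Then $T_H$ can be computed on every input over $\F_q$ of dimension $n$, with probability at least $2/3$. The algorithm uses $R^{O(1)}$ seeds, $R^{O(1)}$ non-adaptive calls to $\cP$, and $R^{O(1)}n^s$ time.
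\end{theorem}

\subsection{Deleting an edge}\label{subsec:deletion}

We subtract the answers on two inputs that differ by a rank-one array at $e$. The errors on two such inputs could be negatively correlated. Among many inputs, however, the average pairwise correlation is almost as large as the squared bias. We therefore use many arrays whose pairwise differences all have rank one.

\begin{lemma}[Edge deletion]\label{lem:deletion}
Let $H$ and $H'=H-e$ be connected patterns, let $R\ge2$ be an integer, and put $M=2R^2+1$. Suppose that $\cP$ is a predictor for $T_H$ with bias at least $1/R$, in dimensions $m_v\ge M$. Then there is a predictor for $T_{H'}$ with bias at least $1/(2R^2)$, in dimensions satisfying $m_v/M\le m'_v\le m_v$. It makes two non-adaptive calls to $\cP$, in time linear in their size.
\end{lemma}
\begin{proof}
Since $H$ is connected, there is a vertex $v\in e\cap V(H')$. Choose disjoint sets $B_1,\dots,B_M\subseteq[m_v]$ of size $\beta=\lfloor m_v/M\rfloor$. Set $m'_v=2\beta$, which lies between $m_v/M$ and $m_v$, and keep the other dimensions. For $w\in e\setminus\{v\}$, let $c_w$ be the all-ones vector if $w\in V(H')$, and the first unit vector otherwise. Define arrays on $e$ by
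\[
Z_a=\mathbf 1_{B_a}\otimes\bigotimes_{w\in e\setminus\{v\}}c_w,\qquad a\in[M].
\]
Write an input of $T_H$ as $(x',y)$, where $y$ is the array on $e$. For $a\ne b$, obtain $\pi_{ab}(x')$ from $x'$ as follows. In every array whose edge contains $v$, keep only the entries with $i_v\in B_a\cup B_b$, and renumber this set as $[2\beta]$. In exactly one of these arrays, negate the entries with $i_v\in B_b$. By the definition of $T_H$,
\begin{equation}\label{eq:deletion}
T_H(x',y+Z_a)-T_H(x',y+Z_b)=T_H(x',Z_a-Z_b)=T_{H'}\bigl(\pi_{ab}(x')\bigr).
\end{equation}

On input $z$ and seed $\rho$, the new predictor picks a uniform ordered pair $a\ne b$ and a uniform $y$. It picks a uniform $x'$ with $\pi_{ab}(x')=z$, by filling the discarded entries at random. It returns
\[
\cP(x',y+Z_a;\rho)-\cP(x',y+Z_b;\rho).
\]
When $z$ is uniform, $x'$, $y$, and $(a,b)$ are independent and uniform.

Let $\chi$ attain the bias of $\cP$, fix $\rho$, and abbreviate $N_a=N^\chi_\rho(x',y+Z_a)$. By~\eqref{eq:deletion}, the expectation of $\chi$ at the error of the new predictor is $\E_{x',y}\E_{a\ne b}N_a\overline{N_b}$. Since $|N_a|\le1$,
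\[
\E_{a\ne b}N_a\overline{N_b}
=\frac{|\sum_aN_a|^2-\sum_a|N_a|^2}{M(M-1)}
\ge\Bigl|\frac1M\sum_aN_a\Bigr|^2-\frac1{M-1}.
\]
Each $N_a$ has mean $\E_xN^\chi_\rho(x)$ over $(x',y)$. We average over $(x',y)$ and then over $\rho$, using Jensen's inequality both times. The new bias is at least $R^{-2}-1/(M-1)=1/(2R^2)$.
\end{proof}

\subsection{From a small bias to the worst case}\label{subsec:walk}

A proposed inverse can be verified, but we have no such test for a proposed count, so we will take a plurality vote. The next lemma gives a condition under which the correct value wins.

\begin{lemma}\label{lem:plurality}
Let $Y$ be a random element of $\F_q$. Suppose that $\E\chi(Y)$ is real and nonnegative for every character $\chi$, and is at least $\alpha$ for some $\chi\ne1$. Then $\Pr[Y=0]-\Pr[Y=c]\ge\alpha/q^3$ for every $c\ne0$.
\end{lemma}
\begin{proof}
By Fourier inversion, the difference equals $\frac1q\sum_\chi\E\chi(Y)\,(1-\operatorname{Re}\chi(c))$. Every term is nonnegative. Since $q$ is prime, each $\chi\ne1$ has $1-\operatorname{Re}\chi(c)\ge1-\cos(2\pi/q)\ge q^{-2}$.
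\end{proof}

Let $\Delta$ be the random input with $\Delta_e=\bigotimes_{v\in e}u_{e,v}$, where all the vectors $u_{e,v}\in\F_q^{m_v}$ are independent and uniform. The following is the variance bound of~\cite{Zam26,CMS26}, written for tuples of tensors.

\begin{lemma}[Rank-one walk]\label{lem:walk}
For a function $g$ from inputs to $[-1,1]$, let $(Pg)(x)=\E_\Delta\, g(x+\Delta)$. Under the uniform distribution, $P^rg$ has the same mean as $g$, and
\[
\Var(P^rg)\le(1-2^{1-s})^{2r}.
\]
\end{lemma}
\begin{proof}
Fix $\chi\ne1$. The functions $x\mapsto\chi(\sum_e\langle\xi_e,x_e\rangle)$ form an orthonormal eigenbasis of $P$. View $\xi_e$ as an $s$-linear form. Averaging over its last argument shows that the eigenvalue at $\xi$ is
\[
\prod_{e\in H}\ \Pr_{u_1,\dots,u_{s-1}}\bigl[\xi_e(u_1,\dots,u_{s-1},\cdot)=0\bigr].
\]
When one argument of a nonzero multilinear form is set to a uniform vector, the form stays nonzero with probability at least $1-1/q\ge1/2$. So for $\xi\ne0$ the eigenvalue lies in $[0,1-2^{1-s}]$. The bound follows from Parseval's identity and $\Var(g)\le1$.
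\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
We use induction on $|H|$. If $|H|=1$, then $T_H$ is the sum of the entries of one array. Let $|H|\ge2$ and $M=2R^2+1$. If $n<RM$, direct evaluation takes $O(n^k)=R^{O(1)}$ time. We may therefore assume that $m_v\ge n/R\ge M$ for all $v$.

\smallskip\noindent\emph{Computing the effect of a perturbation.}
Suppose that $H-e$ is connected. Lemma~\ref{lem:deletion} gives a predictor for $T_{H-e}$ that satisfies the hypothesis of the theorem with $RM$ in place of $R$. By induction, we can compute $T_{H-e}$ on every input of dimension $n$.

Every connected pattern $F\subsetneq H$ is contained in such an $H-e$. Indeed, extend $F$ to $H$ one adjacent edge at a time, and let $e$ be the last edge added. By Lemma~\ref{lem:elementary}(ii), we can thus compute all vertex-weighted sums for all connected $F\subsetneq H$.

Now let $e$ be any edge of $H$, and consider an input with $x_e=\bigotimes_{v\in e}u_v$. The components of $H-e$ are vertex-disjoint, so $T_H(x)$ factors. There is one vertex-weighted sum for each component, with weights $u_v$ on the vertices of $e$ and weight one elsewhere. There is also a factor $\sum_iu_v(i)$ for each $v\in e\setminus V(H-e)$. Hence we can compute $T_H$ on every input in which some array is given as a rank-one product.

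Let $D$ be a sum of $r$ independent copies of $\Delta$. Add its $r|H|$ rank-one arrays to $x$ one at a time. By multilinearity, each addition changes $T_H$ by a value of the kind just described. So for every $x$ we can compute
\begin{equation}\label{eq:correction}
T_H(x+D)-T_H(x)
\end{equation}
with $O(r)$ evaluations by the algorithms obtained from the induction.

\smallskip\noindent\emph{Making the correct answer the most likely one.}
Fix an edge $e$ and write $x=(x',x_e)$. With a fresh seed $\rho$ and a uniform array $y$, define
\[
\cS(x)=\cP(x',x_e+y;\rho)-\cP(x',y;\rho).
\]
We have $T_H(x)=T_H(x',x_e+y)-T_H(x',y)$. For uniform $x$, the arrays $x_e+y$ and $y$ are independent and uniform. Therefore, for every character $\chi$,
\[
\E\,\chi\bigl(\cS(x)-T_H(x)\bigr)=\E_{\rho,x'}\bigl|\E_yN^\chi_\rho(x',y)\bigr|^2\ge\bigl(\E_\rho|\E_xN^\chi_\rho(x)|\bigr)^2 .
\]
Put $\gamma=R^{-2}q^{-3}$. By Lemma~\ref{lem:plurality}, for each $c\ne0$ the function
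\[
g_c(x)=\Pr[\cS(x)=T_H(x)]-\Pr[\cS(x)=T_H(x)+c]
\]
has mean at least $\gamma$.

\smallskip\noindent\emph{Solving almost all inputs.}
Let $\delta=2^{-|H|}/9$, and choose $r=O(\log R)$ with $4q\gamma^{-2}(1-2^{1-s})^{2r}\le\delta$. By Lemma~\ref{lem:walk} and Chebyshev's inequality, all but a $\delta$ fraction of inputs $x$ satisfy $(P^rg_c)(x)\ge\gamma/2$ for every $c\ne0$.

Given $x$, draw $W=\lceil8\gamma^{-2}\ln(q/\delta)\rceil$ independent votes of the form
\[
\cS(x+D)-\bigl(T_H(x+D)-T_H(x)\bigr),
\]
and return the most frequent one. The probability that a vote equals $T_H(x)$ exceeds the probability that it equals $T_H(x)+c$ by exactly $(P^rg_c)(x)$. For a nonexceptional $x$, Hoeffding's inequality bounds the probability that the vote fails by $q\exp(-W\gamma^2/8)\le\delta$. We compute the corrections~\eqref{eq:correction} with enough repetitions that all are right except with probability $\delta$. On a uniform $x$, the procedure then errs with probability at most $3\delta$.

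\smallskip\noindent\emph{Solving all inputs.}
Given $z$, sample a uniform input $y$. For $S\subseteq H$, let $y^S$ have the array $y_e+z_e$ on each $e\in S$ and $y_e$ on the other edges. Multilinearity gives
\[
T_H(z)=\sum_{S\subseteq H}(-1)^{|H|-|S|}\,T_H(y^S).
\]
Each $y^S$ is uniform, so all the terms are computed correctly with probability at least $1-2^{|H|}\cdot3\delta=2/3$. Lemma~\ref{lem:elementary}(i) passes from the dimensions $(m_v)$ to dimension $n$.

In total we make $R^{O(1)}$ direct calls to $\cP$ and $R^{O(1)}$ calls to the inductive algorithms, whose parameter is $RM\le3R^3$. The remaining work is $R^{O(1)}n^s$. The depth of the induction is at most the constant $|H|$, so the claimed bounds follow. Every query is determined by the input and the random choices, so the calls are non-adaptive.
\end{proof}

\section{Reductions for counting modulo a prime}\label{sec:modular}

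We now convert an algorithm satisfying~\eqref{eq:hypothesis} into a predictor for $T_K$. There are two differences to bridge. First, $\cl(G)$ counts all cliques, while $T_K$ counts only those with one vertex in each of $k$ prescribed parts. We cancel the other cliques by an alternating sum, and show that some advantage survives. This already proves Theorem~\ref{thm:parity}. Second, the edges of $G$ are biased bits, while the entries of $T_K$ are uniform field elements. We address this in Section~\ref{subsec:densities}.

The lemmas of this section hold for arbitrary $p$ and $q$, with implied constants depending only on $k$ and $s$.

\subsection{Differencing the average-case algorithm}

A \emph{pair} of dimension $m$ is $x=(x^0,x^1)$, where $x^0$ and $x^1$ are inputs of $T_K$ of dimension $m$ with entries in $\{0,1\}$. Let $\nu_m$ be the distribution on pairs in which all entries are independent $\operatorname{Bernoulli}(p)$ variables. Put
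\[
\Phi(x)=T_K(x^1-x^0)\bmod q .
\]

Suppose that $ktm\le n$. Fix disjoint sets $V_{v,j}\subseteq[n]$ for $v\in[k]$ and $j\in[t]$, each identified with $[m]$. For $e\in K$ and $j\in[t]$, the \emph{cell} $(e,j)$ consists of the $s$-sets with one vertex in $V_{v,j}$ for each $v\in e$. The cells are pairwise disjoint. The \emph{class} $e$ is the union of the cells $(e,1),\dots,(e,t)$.

Given pairs $x_1,\dots,x_t$, sample a \emph{background} by including each $s$-set outside the cells independently with probability $p$. For $\sigma\in\{0,1\}^K$, let $G_\sigma$ be the hypergraph with this background whose edges in each cell $(e,j)$ are given by the array $x_{j,e}^{\sigma_e}$. Define
\[
\cB(x_1,\dots,x_t)=\sum_{\sigma\in\{0,1\}^K}(-1)^{d-|\sigma|}\cA(G_\sigma)\bmod q .
\]
Each call to $\cB$ uses a fresh background, $2^d$ non-adaptive calls to $\cA$, and $O(n^s)$ arithmetic operations.

\begin{lemma}[Cancellation]\label{lem:cancellation}
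For every background, the following identity holds over $\mathbb Z$:
\[
\sum_\sigma(-1)^{d-|\sigma|}\cl(G_\sigma)=\sum_{j=1}^tT_K(x_j^1-x_j^0).
\]
\end{lemma}
\begin{proof}
Consider the contribution of one $k$-set $S$ to the left side. If $S$ contains no $s$-set of some class $e$, then the hypergraph induced on $S$ does not depend on $\sigma_e$, and the contribution is zero.

Otherwise $S$ meets each of the $k$ disjoint sets $\bigcup_jV_{v,j}$, so it has exactly one vertex in each. Say that this vertex is $i_v\in V_{v,j(v)}$. The only subset of $S$ that can belong to class $e$ is $\{i_v:v\in e\}$, so $j(v)$ is constant on every $e\in K$. As $K$ is connected, $j(v)$ takes a single value $j$. The contribution of $S$ is then
\[
\sum_\sigma(-1)^{d-|\sigma|}\prod_{e\in K}x_{j,e}^{\sigma_e}(i_e)=\prod_{e\in K}\bigl(x^1_{j,e}(i_e)-x^0_{j,e}(i_e)\bigr).
\]
Summing over $j$ and $i$ proves the identity.
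\end{proof}

Typically many of the $2^d$ answers are wrong, so a union bound gives nothing. We use instead the Cauchy--Schwarz inequality for box norms, which goes back to Babai, Nisan, and Szegedy~\cite{BNS92}; see also~\cite{Gow07}.

\begin{lemma}[Advantage after differencing]\label{lem:box}
Assume~\eqref{eq:hypothesis}. Let $x_1,\dots,x_t\sim\nu_m$ be independent, and put $Y=\cB(x_1,\dots,x_t)-\sum_j\Phi(x_j)$. Then $\E\chi(Y)$ is real and nonnegative for every character $\chi$, and is at least $\eps^{2^d}$ for some $\chi\ne1$.
\end{lemma}
\begin{proof}
For a complex function $h$ of independent random variables $w_1,\dots,w_d$, define
\[
U_d(h)=\E\prod_{\sigma\in\{0,1\}^d}\mathcal C^{d-|\sigma|}h(w_1^{\sigma_1},\dots,w_d^{\sigma_d}).
\]
Here $w_i^0,w_i^1$ are independent copies of $w_i$, and $\mathcal C$ is complex conjugation. We claim that $U_d(h)$ is real and at least $|\E h|^{2^d}$. For $d=1$ this is an equality. For $d>1$, write $w'=(w_1,\dots,w_{d-1})$. Induction and Jensen's inequality give
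\begin{align*}
U_d(h)&=\E_{w_d^0,w_d^1}\,U_{d-1}\bigl(h(\cdot,w_d^1)\overline{h(\cdot,w_d^0)}\bigr)
\ge\E_{w_d^0,w_d^1}\bigl|\E_{w'}h(w',w_d^1)\overline{h(w',w_d^0)}\bigr|^{2^{d-1}}\\
&\ge\bigl(\E_{w'}|\E_{w_d}h(w',w_d)|^2\bigr)^{2^{d-1}}\ge|\E h|^{2^d}.
\end{align*}

Let $N^\chi(G)=\E\chi(\cA(G)-\cl(G))$, with the expectation over the coins of $\cA$. For a fixed background, $N^\chi$ is a function $h$ of the contents of the $d$ classes, which are independent. By Lemma~\ref{lem:cancellation}, $Y$ is the alternating sum of the errors $\cA(G_\sigma)-\cl(G_\sigma)$. The calls use independent coins, so the conditional expectation of $\chi(Y)$ is $U_d(h)$. Averaging over the background and applying Jensen's inequality once more,
\[
\E\chi(Y)\ge\bigl|\E_{G\sim G^{(s)}(n,p)}N^\chi(G)\bigr|^{2^d}.
\]
Finally, the success probability of $\cA$ equals $\frac1q\sum_\chi\E_GN^\chi(G)$. By~\eqref{eq:hypothesis}, some $\chi\ne1$ has $|\E_GN^\chi(G)|\ge\eps$.
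\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
We may assume $n\ge k$. Take $t=1$ and $m=\lfloor n/k\rfloor\ge n/(2k)$. Given an input $z$ of $T_K$ over $\F_2$ of dimension $m$, sample a uniform $x^0$, set $x^1=x^0\oplus z$, and return $\cB(x)$ for the pair $x=(x^0,x^1)$. Then $\Phi(x)=T_K(z)$. If $z$ is uniform, then $x\sim\nu_m$ with $p=1/2$. By Lemma~\ref{lem:box}, this predictor has bias at least $\eps^{2^d}$. Apply Theorem~\ref{thm:patterns} with $R=\max\{2k,\lceil\eps^{-2^d}\rceil\}$, and then Lemma~\ref{lem:elementary}(iii).
\end{proof}

\subsection{Other densities and moduli}\label{subsec:densities}

We first express an arbitrary input over $\F_q$ through pairs with the correct marginal distribution. This step plays the role of the random binary expansions of~\cite{BBB19}. As in local decoding over the Boolean cube in fixed characteristic~\cite{BSS20}, the number of terms does not depend on $n$. Put
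\[
L=\lceil q/\bar p\rceil,\qquad \Lambda=L^d .
\]

\begin{lemma}[Splitting]\label{lem:splitting}
Given any input $z$ of $T_K$ over $\F_q$ of dimension $m$, one can sample pairs $x^{(1)},\dots,x^{(\Lambda)}$ with $O(\Lambda m^s)$ operations, so that each has distribution $\nu_m$ and $T_K(z)=\sum_\ell\Phi(x^{(\ell)})$.
\end{lemma}
\begin{proof}
For $c\in\F_q$, let $w$ be the largest integer with $w\le pL$ and $w\equiv c\pmod q$. Since $pL\ge q$ and $(1-p)L\ge q$, we have $0\le w\le pL<w+q\le L$. Choose a random weight in $\{w,w+q\}$ with mean $pL$, and then a uniform vector of that weight in $\{0,1\}^L$. Each coordinate of this vector is $\operatorname{Bernoulli}(p)$, and the coordinates sum to $c$ modulo $q$.

For every entry of $z$, independently, draw one such vector with $c$ equal to the entry and an independent one with $c=0$. This gives $0/1$ arrays $a_{e,l}$ and $b_{e,l}$ with
\[
z_e\equiv\sum_{l=1}^L(a_{e,l}-b_{e,l})\pmod q .
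\]
For $\ell\in[L]^K$, let $x^{(\ell)}=\bigl((b_{e,\ell_e})_e,(a_{e,\ell_e})_e\bigr)$. Distinct entries of this pair come from independent vectors, so it has distribution $\nu_m$. The identity follows from multilinearity.
\end{proof}

The $\Lambda$ pairs are strongly dependent, and so the errors of $\cB$ on them could destroy the advantage. We make the errors nearly independent by hiding each pair among many unrelated ones.

A \emph{context} $\tau$ consists of a uniform position $j\in[t]$ and independent samples of $\nu_m$ for the other $t-1$ positions. Let $\tau[x]$ be the $t$-tuple obtained by placing $x$ at position $j$, and let $\Phi(\tau)$ be the sum of $\Phi$ over the other $t-1$ pairs. The following sampling property is standard in direct product theorems~\cite{IJKW10}, and is the kind of property on which the framework of~\cite{HS23} rests.

\begin{lemma}\label{lem:sampler}
Let $g$ be a complex function of $t$ pairs with $|g|\le1$, and let $\mu$ be its mean under $\nu_m^t$. Then
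\[
\E_{x\sim\nu_m}\bigl|\E_\tau\, g(\tau[x])-\mu\bigr|^2\le1/t .
\]
\end{lemma}
\begin{proof}
Put $g_j(x)=\E[g\mid x_j=x]-\mu$. The function $g_j(x_j)$ is the orthogonal projection of $g$ onto the mean-zero functions of $x_j$. These $t$ subspaces are mutually orthogonal, so $\sum_j\E|g_j|^2\le1$. The left side of the claim is $\E|\frac1t\sum_jg_j(x)|^2$, which is at most $\frac1t\sum_j\E|g_j|^2$ by convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
Here $\Lambda$ is a constant. Put $\alpha=\eps^{2^d}$ and $t=\lceil(2\Lambda/\alpha^\Lambda)^2\rceil=\eps^{-O(1)}$. If $n<kt$, count the cliques directly. Otherwise let $m=\lfloor n/(kt)\rfloor\ge n/(2kt)$.

The seed of our predictor is a tuple $\rho=(\tau_1,\dots,\tau_\Lambda)$ of independent contexts. On input $z$, the predictor applies Lemma~\ref{lem:splitting} and returns
\[
\cP(z;\rho)=\sum_{\ell=1}^\Lambda\cB\bigl(\tau_\ell[x^{(\ell)}]\bigr).
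\]
If $\cB$ made no errors, this would be $T_K(z)+\sum_\ell\Phi(\tau_\ell)$. The second term is unknown, but it depends only on the seed.

Let $\chi\ne1$ be given by Lemma~\ref{lem:box}, and define
\[
g(x_1,\dots,x_t)=\E\,\chi\Bigl(\cB(x_1,\dots,x_t)-\sum_j\Phi(x_j)\Bigr),\qquad h(x)=\E_\tau\, g(\tau[x]).
\]
The mean $\mu$ of $g$ lies in $[\alpha,1]$. The calls to $\cB$ use independent coins, so
\[
N^\chi_\rho(z)=\chi\Bigl(\sum_\ell\Phi(\tau_\ell)\Bigr)\cdot\E\prod_\ell g\bigl(\tau_\ell[x^{(\ell)}]\bigr),
\]
where the expectation is over the splitting of $z$. The first factor has absolute value one and does not depend on $z$. The contexts are independent of each other and of the splitting. Hence
\[
\E_\rho\bigl|\E_zN^\chi_\rho(z)\bigr|
\ge\Bigl|\E\prod_\ell h(x^{(\ell)})\Bigr|
\ge\mu^\Lambda-\sum_\ell\E\bigl|h(x^{(\ell)})-\mu\bigr|
\ge\alpha^\Lambda-\frac{\Lambda}{\sqrt t}\ge\frac{\alpha^\Lambda}2 .
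\]
The second inequality replaces the factors by $\mu$ one at a time, using $|h|\le1$. The third uses Lemma~\ref{lem:sampler} and $x^{(\ell)}\sim\nu_m$.

Thus Theorem~\ref{thm:patterns} applies with $R=2kt\ge2/\alpha^\Lambda$. Sampling a seed takes $O(n^s)$ time, and a call to $\cP$ takes $O(n^s)$ time and $O(1)$ non-adaptive calls to $\cA$. Lemma~\ref{lem:elementary}(iii) completes the proof.
\end{proof}

\section{Reductions for exact counting}\label{sec:exact}

An algorithm that outputs $\cl(G)$ with probability $\eps$ has an advantage modulo every prime $q\ge2/\eps$. To recover the integer count we need primes that grow with $n$, and Theorem~\ref{thm:modular} is too costly for these because its exponent depends on $q$. That loss came from multiplying $\Lambda$ small advantages.

It can be avoided if the values $\Phi(\tau)$ of the contexts are known, since each of the $\Lambda$ terms can then be decoded separately. We compute these values by repeatedly doubling the dimension. This is the bootstrapping method of Impagliazzo and Wigderson~\cite{IW01}, which Goldreich and Rothblum brought to fine-grained complexity through sample-aided reductions~\cite{GR18,GR20}. It applies to our problem because Lemmas~\ref{lem:cancellation} and~\ref{lem:box} turn one algorithm on $G^{(s)}(n,p)$ into an algorithm for sums of independent instances, in every smaller dimension. The result is a second reduction for modular counting, which is adaptive and loses logarithmic factors but is polynomial in $q$.

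\subsection{Growing moduli}

\begin{proposition}\label{prop:growing}
There is a constant $C=C(k,s)$ with the following property. Assume~\eqref{eq:hypothesis}, where $p$, $q$, and $\eps$ may depend on $n$. Then $T_K$ can be computed on every input over $\F_q$ of dimension $n$, with probability at least $2/3$, using $O(Q)$ calls to $\cA$ and $O(Qn^s)$ time, where $Q=(q\log n/(\eps\bar p))^C$.
\end{proposition}
\begin{proof}
With $\Lambda$ as in Lemma~\ref{lem:splitting}, set
\[
J=1+\lceil\log_2n\rceil,\quad
\gamma=\frac{\eps^{2^d}}{q^3},\quad
\eta=\frac1{30\Lambda J},\quad
t=\Bigl\lceil\frac{8q}{\eta\gamma^2}\Bigr\rceil,\quad
W=\Bigl\lceil\frac8{\gamma^2}\ln\frac{2q}\eta\Bigr\rceil .
\]
The numbers $\Lambda$, $J$, $t$, and $W$ are polynomial in $q\log n/(\eps\bar p)$. If $n<kt$, evaluate $T_K$ directly. Otherwise let $m_*$ be the largest power of two with $ktm_*\le n$.

\smallskip\noindent\emph{Decoding with a table.}
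Let $m\le m_*$. A \emph{table} of dimension $m$ consists of independent contexts $\tau_1,\dots,\tau_W$ together with their true values $\Phi(\tau_1),\dots,\Phi(\tau_W)$. Given a table and a pair $x$, the \emph{decoder} returns the most frequent of the votes
\[
\cB(\tau_w[x])-\Phi(\tau_w),\qquad w\in[W].
\]
For $c\ne0$, let $g_c(x_1,\dots,x_t)$ be the probability that $\cB$ outputs $\sum_j\Phi(x_j)$, minus the probability that it outputs $\sum_j\Phi(x_j)+c$. By Lemmas~\ref{lem:box} and~\ref{lem:plurality}, $g_c$ has mean at least $\gamma$. By Lemma~\ref{lem:sampler} and Chebyshev's inequality,
\[
\Pr_{x\sim\nu_m}\bigl[\E_\tau\, g_c(\tau[x])<\gamma/2\text{ for some }c\ne0\bigr]\le\frac{4q}{t\gamma^2}\le\frac\eta2 .
\]
For any other $x$, the votes from a random table are independent. By Hoeffding's inequality, the decoder then misses $\Phi(x)$ with probability at most $q\exp(-W\gamma^2/8)\le\eta/2$. So its error is at most $\eta$, over the table, the pair $x\sim\nu_m$, and the coins of $\cB$.

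Call a table \emph{good} if, with that table fixed, the error over $x\sim\nu_m$ and the coins is at most $1/(3\Lambda)$. By Markov's inequality, a random table is good except with probability $3\Lambda\eta=1/(10J)$.

A good table lets us compute $T_K(z)$ for \emph{every} $z$ of dimension $m$. Split $z$ by Lemma~\ref{lem:splitting}, decode the $\Lambda$ pairs, and add the results. Each pair has distribution $\nu_m$, so the sum is correct with probability at least $2/3$. Repetition with the same table gives error $\zeta$ with $O(\Lambda W\log(1/\zeta))$ calls to $\cB$.

\smallskip\noindent\emph{Building the tables.}
Sample the contexts for all the dimensions $m=1,2,4,\dots,m_*$ in advance. There are at most $J$ dimensions. With probability at least $9/10$, all these lists of contexts form good tables when given their true values. Condition on contexts for which this holds.

In dimension one, compute the values directly. Suppose that the table of dimension $m<m_*$ is complete. The contexts of dimension $2m$ contain fewer than $Wt$ pairs. By Lemma~\ref{lem:elementary}(i), the value of each pair is a sum of at most $2^k$ evaluations of $T_K$ in dimension $m$, which we compute using the completed table. Finally, $m_*>n/(2kt)$, so the target input requires at most $(2kt)^k$ evaluations in dimension $m_*$.

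Altogether there are at most $I=2^kJWt+(2kt)^k$ evaluations. Run each with error $1/(10I)$. Until the first wrong evaluation, every table in use has its true values. So all evaluations are correct with conditional probability at least $9/10$, and the overall success probability is at least $4/5$.

An evaluation reads one stored table and makes no recursive calls. Hence the total number of calls to $\cB$ is $O(I\Lambda W\log I)$, which gives the claimed bounds.
\end{proof}

\subsection{Recovering integer counts}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take the $1+\lceil k\log_2n\rceil$ smallest primes that are at least $2/\eps$. Their product exceeds $n^k\ge\cl(G)$. Since the $j$th prime is $O(j\log j)$, they are all $O((1/\eps+\log n)^2)$. For each such prime $q$,
\[
\Pr[\cA(G)\equiv\cl(G)\pmod q]\ge\eps\ge\frac1q+\frac\eps2 .
\]
Proposition~\ref{prop:growing} and Lemma~\ref{lem:elementary}(iii) therefore give $\cl(G)\bmod q$ for any target $G$. Repeat each computation $O(\log n)$ times, so that all the residues are correct with probability at least $2/3$, and combine them by the Chinese remainder theorem.
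\end{proof}

\paragraph{Induced subgraphs.}
Dalirrooyfard, Lincoln, and Vassilevska Williams~\cite{DLW20} extended the low-error reduction of~\cite{BBB19} to other subgraphs. Our reductions extend in the same direction. For an $s$-uniform hypergraph $\Gamma$ on $k$ vertices, let $\ind_\Gamma(G)$ be the number of $k$-sets that induce a copy of $\Gamma$ in $G$. Put $a_\Gamma=k!/|\Aut\Gamma|$.

\begin{corollary}[Induced subgraph counts]\label{cor:induced}
Theorem~\ref{thm:exact} holds with $\ind_\Gamma$ in place of $\cl$. So does Theorem~\ref{thm:modular}, provided that $q\nmid a_\Gamma$.
\end{corollary}
\begin{proof}
The indicator that a $k$-set induces $\Gamma$ is a sum over the $a_\Gamma$ labelled copies of $\Gamma$ on that set. Each summand is a product of edge indicators and non-edge indicators. In the proof of Lemma~\ref{lem:cancellation} the same $k$-sets cancel, and in the remaining ones each non-edge changes the sign. So that lemma holds for $\ind_\Gamma$, with its right side multiplied by $c=(-1)^{d-|E(\Gamma)|}a_\Gamma$.

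This identity is the only property of $\cl$ that we used to compute $T_K$ from $\cA$. When $q\nmid a_\Gamma$, the proofs therefore apply to $c^{-1}\cA$ and $c^{-1}\ind_\Gamma$ modulo $q$. For exact counting, take the primes to be larger than $k$ as well.

Finally, $\ind_\Gamma(G)$ is a sum of $a_\Gamma$ evaluations of $T_K$, one for each labelled copy of $\Gamma$ on $[k]$. Use the arrays of Lemma~\ref{lem:elementary}(iii), with the complement of $G$ on the non-edges of the copy.
\end{proof}

\section{Discussion and Open Problems}\label{sec:discussion}

For fixed $k$ and constant edge density, our reductions reach the optimal success thresholds. We have not optimized their overhead, and two quantitative questions remain.

\paragraph{Dependence on the advantage.}
Differencing raises the advantage to the power $2^d$, and each edge deletion squares it again. The exponent we obtain in Theorem~\ref{thm:parity} is therefore exponential in $k^2$. For the parity of triangles, $O(\eps^{-2})$ calls suffice~\cite{CMS26}, which is much better than our bound in that case. Can the exponent be made independent of $k$? Under the randomized Exponential Time Hypothesis, this would rule out even advantage $n^{-o(k)}$ in time $n^{o(k)}$.

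\paragraph{Sparse hypergraphs.}
Theorem~\ref{thm:exact} preserves the running-time exponent whenever $\eps$ and $\bar p$ are $n^{-o(1)}$. For polynomially small $p$ it loses a large power of $1/p$. The low-error reduction of~\cite{BBB19} loses only $p^{-d}$, up to logarithmic factors. We do not know whether that overhead can be combined with an arbitrarily small constant success probability.

\end{document}
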